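\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\f}[2]{\frac{#1}{#2}}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\ind}{\mathbf{1}}
\def\a{\alpha}
\def\b{\beta}
\def\d{\partial}
\def\e{\epsilon}
\def\g{\gamma}
\def\la{\lambda}
\def\om{\omega}
\def\t{\theta}
\def\vp{\varphi}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\X{\mathbb{X}}
\def\Z{\mathbb{Z}}
\def\bE{\mathbf{E}}
\def\bQ{\mathbf{Q}}
\def\ff{\mathfrak{f}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cX{\mathcal{X}}

\begin{document}

\title[Fractional KPZ equation of every order]{Convergence and divergence for the KPZ equation with fractional noise of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}

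\begin{abstract}
We study the KPZ equation driven by the spatial derivative of order $\gamma\ge0$ of space-time white noise, mollified at scale $\epsilon$. Hoshino proved that the renormalized solutions converge if $\gamma<1/4$. We treat all the remaining orders. If $\gamma\ge1/4$, the solutions diverge for every choice of renormalization constants, unless the noise is multiplied by a factor $O(\epsilon^{\gamma-1/4})$, or $O(|\log\epsilon|^{-1/4})$ when $\gamma=1/4$. With a factor of exactly this size they converge, globally in time, to the solution of the KPZ equation driven by a new white noise. This was known for $\gamma=1$. For $1/4\le\gamma<1/2$ we also find the small-scale limit of the equation without any factor.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{align}\label{eq:formal}
\d_th(t,x)=\d_x^2h(t,x)+(\d_xh(t,x))^2+\d_x^\g\xi(t,x)
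\end{align}
on $[0,\infty)\times\T$, where $\T=\R/\Z$, $\xi$ is a space-time white noise, $\g\ge0$, and $\d_x^\g=-(-\d_x^2)^{\g/2}$. For $\g=0$ it is the KPZ equation, which was solved pathwise by Hairer \cite{Hai13,Hai14}.

Since $\d_xh$ is only a distribution, \eqref{eq:formal} has to be defined by approximation. Fix a real function $\rho\in C_c^\infty(\R^2)$ which is even in $x$ and has integral one. Put $\rho_\e(t,x)=\e^{-3}\rho(\e^{-2}t,\e^{-1}x)$ and $\xi_\e=\xi*\rho_\e$. Given constants $C_\e\in\R$ and amplitudes $\la_\e\in(0,1]$, we consider
\begin{align}\label{eq:main}
\d_th_\e=\d_x^2h_\e+(\d_xh_\e)^2-C_\e+\la_\e\d_x^\g\xi_\e,\qquad h_\e(0,\cdot)=h_0.
\end{align}

Hoshino \cite{Hos} proved that for $\g<\f14$, $\la_\e=1$ and suitable $C_\e$, the solutions converge locally in time. The equation is subcritical up to $\g=\f12$, but from $\g=\f14$ on, the Wick square of the gradient of the linear solution has divergent variance. Hairer \cite{Hai24} showed that for $\g=1$ and $\la_\e=\e^{3/4}$ this square turns into a new white noise, and that $h_\e$ converges in law to the solution of the KPZ equation driven by it. He proposed a general rule which predicts the same for $\la_\e=\e^{\g-1/4}$ and every $\g>\f14$, and for some power of $|\log\e|$ when $\g=\f14$. The statement for general $\g>\f14$ is also recorded as an expected one in \cite{DG}.

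We prove this prediction together with its converse. The converse does not follow from the variance blowup, since the divergence of one term of a perturbative expansion says nothing about the solution itself. Set $\t=\max(\f12-\g,\f14)$ and
\begin{align}\label{eq:sigma}
\sigma_\e^2=\la_\e^4\times
\begin{cases}
1,&0\le\g<\f14,\\
\f1{2\pi}\log\f1\e,&\g=\f14,\\
\kappa\,\e^{1-4\g},&\g>\f14,
\end{cases}
\end{align}
where, with $\hat\rho(\om,k)=\int\rho(t,x)e^{-i(\om t+kx)}dtdx$,
\[\kappa=\f1{2\pi^2}\int_{\R^2}\f{|k|^{4\g+4}|\hat\rho(\om,k)|^4}{(\om^2+k^4)^2}d\om dk.\]
Let $\cX^\eta$ be the completion of the smooth functions on $[0,\infty)\times\T$ under the uniform norms on $[0,T]\times\T$ and the parabolic $\eta$-H\"older norms on $[t_0,T]\times\T$, for all $0<t_0<T<\infty$.

\begin{theo}\label{thm:main}
Let $\g\ge0$, $0<\eta<\t$ and $h_0\in C(\T)$. There exist constants $C_\e$ for which $h_\e$ is tight in $\cX^\eta$ as $\e\downarrow0$ if and only if $\sigma_\e$ stays bounded. More precisely, the following statements hold, where in {\rm(1)} and {\rm(2)} we use the constants $C_\e\sim c_{\g,\rho}\la_\e^2\e^{-1-2\g}$ of Proposition \ref{prop:const}.
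\begin{enumerate}
\item If $\g<\f14$ and $\la_\e\to\la_0$, then $h_\e\to\log Z$ in probability in $\cX^\eta$, where $Z$ is the It\^o solution of $\d_tZ=\d_x^2Z+\la_0Z\d_x^\g\xi$ with $Z(0)=e^{h_0}$.
\item If $\g\ge\f14$ and $\sigma_\e\to\sigma<\infty$, then $h_\e\to\log Z$ in law in $\cX^\eta$, jointly with $\xi$. Here $Z$ is the It\^o solution of
\begin{align}\label{eq:SHE}
\d_tZ=\d_x^2Z+\sigma Z\tilde\xi
\end{align}
with $Z(0)=e^{h_0}$, and $\tilde\xi$ is a space-time white noise independent of $\xi$.
\item Let $\g\ge\f14$, and let $\nu$ be a probability measure with compact support in $(0,\infty)\times\T$. There is $C<\infty$ such that, for all small $\e$, all choices of $C_\e$ and $\la_\e$, and all intervals $I$,
\begin{align}\label{eq:anti}
\P\Big(\int h_\e d\nu\in I\Big)\le C(1+|I|)\big(\sigma_\e^{-1}+\e^{1/16}\big).
\end{align}
\end{enumerate}
\end{theo}

For $\la_\e=1$, part (3) shows that the range $\g<\f14$ of \cite{Hos} is optimal for the solutions. If $\g\ge\f14$, then no constants $C_\e$ give convergence along any subsequence, even in law, whether at a single point or as distributions. The next theorem describes this case further in the rest of the subcritical range.

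\begin{theo}\label{thm:meso}
Let $\f14\le\g<\f12$ and $\la_\e=1$.
\begin{enumerate}
\item The left-hand side of \eqref{eq:anti} is at most $C((1+|I|)\sigma_\e^{-1}+\e^{1/2-\g})$. Thus the fluctuations of $h_\e$ are at least of order $\sigma_\e$.
\item Let $h_0=0$ and let $C_\e$ be as in Proposition \ref{prop:const}. Then $h_\e(\sigma_\e^{-4}t,\sigma_\e^{-2}x)$ converges in law, locally uniformly on $[0,\infty)\times\R$, to $\log Z$, where $Z$ solves \eqref{eq:SHE} on the real line with $\sigma=1$ and $Z(0)=1$.
\end{enumerate}
\end{theo}

The length $\sigma_\e^{-2}$ is much larger than $\e$ exactly when $\g<\f12$, which is how the subcritical threshold enters. We do not determine the exact order of the fluctuations in (1). Comparison with the KPZ equation on a large torus \cite{DGK} suggests $\sigma_\e^{3/2}$.

The tightness in Theorem \ref{thm:main} is Proposition \ref{prop:tight}, and the limits in both theorems are identified in Propositions \ref{prop:sub} and \ref{prop:super}. The statements on divergence follow from Propositions \ref{prop:weak} and \ref{prop:strong}.

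We mention other related work. Gerencs\'er and Toninelli \cite{GT} treat every $\g>\f14$ at a weaker coupling, for which the limit is Gaussian. Dareiotis and Gerencs\'er \cite{DG} treat $\g=1$ with mollification in space only, and allow nonlinear stochastic heat equations. Variance blowup in other problems is studied in \cite{GH,GHS}. For $\g<\f14$ the It\^o theory is developed in \cite{HHLNT,Ger}, and \cite{Ger} also contains a Wong--Zakai theorem. We include Theorem \ref{thm:main}(1) mainly for completeness; our contribution is the range $\g\ge\f14$.

The proofs do not use regularity structures. We start from the Feynman--Kac formula, as in \cite{GuT,Par}, and tilt the Wiener measure by the self-interaction of the path, as in \cite{GRZ}. The tilted measure turns out to be uniformly log-concave, and this allows us to estimate all Wiener chaoses at once. For the divergence we perturb the variance of the noise, an idea related to those of \cite{Cha,Lac}.

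Section \ref{sec:notation} fixes notation and lists the results that we quote. Section \ref{sec:ren} defines $C_\e$ and studies the tilted measure, and Section \ref{sec:est} gives the uniform estimates. Convergence is proved in Section \ref{sec:sub} ($0\le\g<\f14$) and Section \ref{sec:super} ($\g\ge\f14$), and divergence in Section \ref{sec:div}.

\section{Notations and tools}\label{sec:notation}

\subsection{Notations}
In view of Theorem \ref{thm:meso}, we consider \eqref{eq:main} on $\T_L=\R/L\Z$ with $L\ge1$. We write $\la=\la_\e$ and always take $\e$ sufficiently small. The constants $C$ and those implicit in $\lesssim$ do not depend on $\e,\la,L$. Put $\Lambda=\f{2\pi}L\Z$ and $e_k(x)=e^{ikx}$. For a spatial frequency $k$ and a temporal frequency $\om$ we abbreviate
\[\int_k=\f1L\sum_{k\in\Lambda},\qquad\int_\om=\f1{2\pi}\int_\R d\om,\qquad\br k=1+|k|,\qquad\bar k=|k|\wedge\e^{-1}.\]
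Thus $f=\int_k\hat f(k)e_k$, where $\hat f(k)=\int_{\T_L}fe_{-k}$. We often use that $\int_kF\le F(0)+\int_\R F$ if $F\ge0$ is a nonincreasing function of $|k|$. We write $(f,g)=\int fg$, and denote by $\|\cdot\|$ the $L^2$ norm of a function and by $\|\cdot\|_m$ the $L^m$ norm of a random variable.

Replacing $(\rho,\e)$ by $(\rho_c,\e/c)$ does not change $\xi_\e$, and changes $\sigma_\e$ by a factor $1+o(1)$. So we may assume that $\rho$ is supported in $\{|t|\le\f12\}$. The smooth Gaussian field $V=\la\d_x^\g\xi_\e$ has covariance
\[R(t,x)=\int_k\int_\om S(\om,k)e^{i(\om t+kx)},\qquad S(\om,k)=\la^2|k|^{2\g}|\hat\rho(\e^2\om,\e k)|^2,\]
with $0^0=1$. Both $R$ and $S$ are even in each variable. The strength of $V$ at scale $\e$ is
\[\b=\la\e^{1/2-\g}.\]
The support of $\rho$ and the rapid decay of $\hat\rho$ give
\begin{gather}
|\d_x^jR(t,x)|\lesssim\b^2\e^{-4-j}\ind_{|t|\le\e^2}\qquad(j=0,1,2),\label{eq:R}\\
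S(\om,k)\lesssim a(k):=b(k)\br{\e k}^{-2},\qquad b(k):=\la^2(1+\bar k)^{2\g}.\label{eq:S}
\end{gather}

\subsection{The Cole--Hopf transformation}
Let $B$ be a Brownian motion with generator $\d_x^2$ and $B_0=0$. Its expectation is denoted by $\bE$, and that of the noise by $\E$. For $f\in C(\T_L)$ set
\[U_{s,t}f(x)=\bE\Big[f(x+B_{t-s})\exp\Big(\int_0^{t-s}V(t-r,x+B_r)dr-C_\e(t-s)\Big)\Big]\]
and $Z^f(t,x)=Z_\e^f(t,x)=U_{0,t}f(x)$. Then $Z^f$ solves $\d_tZ=\d_x^2Z+(V-C_\e)Z$, and the solution of \eqref{eq:main} is $h_\e=\log Z^f$ with $f=e^{h_0}$.

The operators $U_{s,t}$ preserve positivity and satisfy $U_{s,t}U_{r,s}=U_{r,t}$. In particular,
\begin{align}\label{eq:comp}
|Z^f-Z^g|\le Z^1\sup|f-g|.
\end{align}
The operator $U_{s,t}$ depends only on $\xi$ in the time interval $[s-\f{\e^2}2,t+\f{\e^2}2]$, and has the law of $U_{0,t-s}$. Its transpose $U_{s,t}^*$ is the operator $U_{0,t-s}$ built from the field $V(t-\cdot,\cdot)$, which has the law of $V$.

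\subsection{Quoted results}
Besides Kolmogorov's criterion and Girsanov's theorem, we use the following facts.
\begin{enumerate}
\item[(T1)] If $F$ belongs to the $n$-th Wiener chaos, then $\|F\|_m\le(m-1)^{n/2}\|F\|_2$ for $m\ge2$. Under a standard Gaussian measure, every smooth Lipschitz function $F$ satisfies $\log Ee^F\le EF+\f12\sup|\nabla F|^2$.
\item[(T2)] \cite{BL} Under a probability measure $e^{-W(x)}dx$ on $\R^n$ with $\nabla^2W\ge c>0$, one has $\operatorname{Var}F\le c^{-1}E|\nabla F|^2$.
\item[(T3)] \cite{KS,Shi,BG} Let $\X=\T$ or $\R$. Let $Z$ be a continuous adapted field on $[0,\infty)\times\X$ with deterministic $Z(0)$ and $\sup_{t\le T,x}\E Z(t,x)^2<\infty$ for all $T$. Suppose that, for every $\vp\in C_c^\infty(\X)$,
\begin{align}\label{eq:M}
M_t(\vp)=(Z(t),\vp)-(Z(0),\vp)-\int_0^t(Z(s),\vp'')ds
\end{align}
is a martingale with quadratic variation $\sigma^2\int_0^t\|Z(s)\vp\|^2ds$. Then, on an extension of the probability space, there is a white noise $\tilde\xi$ such that $M_t(\vp)=\sigma\int_0^t\int Z\vp\,d\tilde\xi$, and $Z$ is the unique It\^o solution of \eqref{eq:SHE}.
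\item[(T4)] \cite{Mue,Shi} Almost surely, the solution of \eqref{eq:SHE} on $\R$ with $Z(0)=1$ is strictly positive everywhere.
\end{enumerate}

\section{Renormalization}\label{sec:ren}

Half of the variance of $\int_0^tV(t-s,x+B_s)ds$, for a fixed path $B$, is
\[\Phi_t(B)=\f12\int_0^t\int_0^tR(s-s',B_s-B_{s'})dsds'.\]
For real $e\in L^2[0,t]$, put $X(e)=2^{-1/2}\int e\,dB$, and let $D_e$ be the derivative in the direction $\sqrt2\int_0^\cdot e$. Thus $X(e)$ has variance $\|e\|^2$, and $D_eX(e')=(e,e')$. We have
\begin{align}\label{eq:hess}
D_eD_{e'}\Phi_t=\int_0^t\int_0^t\d_x^2R(s-s',B_s-B_{s'})\Big(\int_{s'}^se\Big)\Big(\int_{s'}^se'\Big)dsds'.
\end{align}
If $|s-s'|\le\e^2$, then $|\int_{s'}^se|\le(|e|*\ind_{[-\e^2,\e^2]})(s)$, and this function has $L^2$ norm at most $2\e^2\|e\|$. Hence \eqref{eq:R} gives, for every path,
\begin{align}\label{eq:Phi}
|\Phi_t|\lesssim\b^2\e^{-2}t,\qquad|D_e\Phi_t|\lesssim\b^2\e^{-1}\sqrt t\,\|e\|,\qquad|D_eD_{e'}\Phi_t|\lesssim\b^2\|e\|\|e'\|.
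\end{align}

\subsection{The renormalization constant}

\begin{prop}\label{prop:const}
Let $\ff(t)=\log\bE e^{\Phi_t}$. The limit $C_\e:=\lim_{t\to\infty}\ff(t)/t$ exists, and $N(t):=e^{\ff(t)-C_\e t}$ satisfies
\begin{align}\label{eq:N}
|\log N(t)|\lesssim\b^2(1\wedge\e^{-2}t).
\end{align}
If $\e\to0$ and $\b\to0$, then $C_\e\sim c_{\g,\rho}\la^2\e^{-1-2\g}$, where
\[c_{\g,\rho}=\f1{4\pi^2}\int_{\R^2}\f{|k|^{2\g+2}|\hat\rho(\om,k)|^2}{\om^2+k^4}d\om dk.\]
\end{prop}

\begin{proof}
By \eqref{eq:R}, $\Phi_{t+s}(B)$ differs from $\Phi_t(B)+\Phi_s(B_{t+\cdot}-B_t)$ by at most $C\b^2$. Therefore $|\ff(t+s)-\ff(t)-\ff(s)|\le C\b^2$. The limit exists by subadditivity, and $|\ff(nt)-n\ff(t)|\le Cn\b^2$ yields $|\ff(t)-C_\e t|\le C\b^2$. Together with $|\ff(t)|\lesssim\b^2\e^{-2}t$, this proves \eqref{eq:N}.

By (T1) and \eqref{eq:Phi}, we have $0\le\ff(t)-\bE\Phi_t\lesssim\b^4\e^{-2}t$. Moreover,
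\[\lim_{t\to\infty}\f{\bE\Phi_t}t=\f12\int_\R\bE R(s,B_{|s|})ds=\int_k\int_\om\f{S(k^2\om,k)}{1+\om^2}.\]
This is $\la^2\e^{-1-2\g}=\b^2\e^{-2}$ times a Riemann sum converging to $c_{\g,\rho}$.
\end{proof}

We use this $C_\e$ until the end of Section \ref{sec:super}.

\subsection{The tilted measure}
Define $\bE_t[F]=\bE[Fe^{\Phi_t}]/\bE[e^{\Phi_t}]$. The functional $\Phi_t$ may have large fluctuations. What we use is that its Hessian is small.

\begin{lemm}\label{lem:tilt}
If $\b$ is small enough, the following hold uniformly in $t>0$.
\begin{enumerate}
\item $\bE_t|B_t|^m\lesssim t^{m/2}$ for every $m>0$.
\item $|\bE_te^{iX(e)}-\bE e^{iX(e)}|\lesssim\b^2$ uniformly in $e$.
\item If $I_0,\dots,I_n\subset[0,t]$ are intervals at mutual distance at least $\e^2$, and $e$ equals a constant $p_j$ on $I_j$, then
\[\Big|\bE_t\exp\Big(i\int_0^te\,dB\Big)\Big|\le\prod_{j=0}^n\f3{1+p_j^2|I_j|}.\]
\end{enumerate}
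\end{lemm}

\begin{proof}
Take $\b$ so small that the Hessian in \eqref{eq:Phi} has norm at most $\f12$. We apply (T2) to the polygonal approximations of $B$ and pass to the limit, using that $\Phi_t$ is bounded and continuous. This gives
\begin{align}\label{eq:poincare}
\bE_tF^2\le(\bE_tF)^2+2\bE_t\|DF\|^2
\end{align}
for the functionals $F$ below. Since $\Phi_t$ is even, $\bE_tB_t=0$ and so $\bE_tB_t^2\le4t$. Taking $F=|B_t|^m$ for $m=2,3,\dots$ proves (1) by induction.

Let $\|e\|=1$. The functional $D_e\Phi_t$ is odd, so \eqref{eq:poincare} and \eqref{eq:Phi} give $\bE_t|D_e\Phi_t|\lesssim\b^2$. By Gaussian integration by parts, $c(y)=\bE_te^{iyX(e)}$ satisfies
\[c'(y)=-yc(y)+i\bE_t[e^{iyX(e)}D_e\Phi_t].\]
Hence $|c(y)-e^{-y^2/2}|\lesssim\b^2e^{-y^2/2}\int_0^{|y|}e^{z^2/2}dz\lesssim\b^2$, which is (2).

For (3), put $X_j=X(|I_j|^{-1/2}\ind_{I_j})$, and condition on all $X(e')$ with $e'$ orthogonal to every $\ind_{I_j}$. The conditional density of $(X_j)_j$ under $\bE_t$ is proportional to $\exp(-\f12|x|^2+\Phi_t)$. By \eqref{eq:hess} and the separation of the intervals, $\d_{x_i}\d_{x_j}\Phi_t=0$ for $i\ne j$. So the $X_j$ are conditionally independent, with densities of the form $e^{-W}$, where $\f12\le W''\le\f32$. For such a density,
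\[y^2\Big|\int e^{iyx}e^{-W(x)}dx\Big|\le\int\big((W')^2+W''\big)e^{-W}=2\int W''e^{-W}\le3.\]
Under the conditioning, $\int e\,dB$ is a constant plus $\sum_jp_j(2|I_j|)^{1/2}X_j$. Since $1\wedge\f3{2z}\le\f3{1+z}$ for $z>0$, we obtain (3).
\end{proof}

\section{Uniform estimates}\label{sec:est}

In Sections \ref{sec:est}--\ref{sec:super} we assume that $\sigma_\e$ is bounded, and constants may depend on the bound. Then $\b\lesssim\e^\t$, so that Lemma \ref{lem:tilt} applies.

\subsection{Wiener chaos expansion}
Writing the exponential in $U_{0,t}$ as $e^{\Phi_t-C_\e t}$ times a Wick exponential, we obtain the chaos expansion $Z^f=N(t)\sum_{n\ge0}Z_n^f$, where
\[Z_n^f(t,x)=\f1{n!}\int_{[0,t]^n}\bE_t\Big[f(x+B_t):\!\prod_{j=1}^nV(t-s_j,x+B_{s_j})\!:\Big]ds.\]
For a finite signed measure $\nu$ on $\T_L$, set
\begin{align}\label{eq:G}
G(s,k)=\ind_{[0,t]^n}(s)\int\bE_t\big[f(x+B_t)e^{i\sum_jk_j(x+B_{s_j})}\big]\nu(dx),
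\end{align}
and let $\hat G(\om,k)$ be its Fourier transform in $s\in\R^n$. By Wick's formula, \eqref{eq:S} and Plancherel's theorem,
\begin{align}
\E\Big|\int Z_n^f(t)d\nu\Big|^2&=\f1{n!}\int_{k_1,\dots,k_n}\int_{\om_1,\dots,\om_n}|\hat G(\om,k)|^2\prod_jS(\om_j,k_j)\label{eq:iso}\\
&\le C^n\int_{k_1,\dots,k_n}\prod_ja(k_j)\int_{0<s_1<\dots<s_n<t}|G(s,k)|^2ds.\label{eq:white}
\end{align}
The sums over frequencies are controlled by the following lemma. Put $\a=1-2\t=2\g\wedge\f12$.

\begin{lemm}\label{lem:schur}
For $\mu\ge1$, let $w(p)=(\mu+\bar p^2)^{-1}$ and $\psi(p)=\mu^{\a/2}+b(p)$. Then, uniformly in $\mu,p,q$,
\begin{gather*}
\psi(p)\lesssim(\mu+\bar p^2)^{\a/2},\qquad a(p-q)\lesssim\mu^{-\a/2}\psi(p)\psi(q),\\
\int_ka(p-k)w(k)\psi(k)\lesssim\mu^{-\t}\psi(p).
\end{gather*}
\end{lemm}

\begin{proof}
The first bound follows from $\la\le1$ if $\g\le\f14$, and from $\la^2\e^{1/2-2\g}\lesssim1$ if $\g>\f14$. The second follows from $a(p-q)\lesssim b(p)+b(q)$.

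For the third, note that $\mu^{\a-1/2}=\mu^{-\t}\mu^{\a/2}\le\mu^{-\t}\psi(p)$. On $\{|k|>\e^{-1}\}$ the function $w\psi$ is constant, and $\int_ka\lesssim\e^{-1}\psi(\e^{-1})$. So this region contributes at most $C\e^{-1}(\mu+\e^{-2})^{\a-1}\le C\mu^{\a-1/2}$. The other region contributes at most a constant times
\[\psi(p)\int_k\ind_{|k|\le\e^{-1}}w\psi+\int_k\ind_{|k|\le\e^{-1}}w\psi^2.\]
The first sum is $\lesssim\int_k(\mu+k^2)^{\a/2-1}\lesssim\mu^{-\t}$. If $\g<\f14$, the second is $\lesssim\int_k(\mu+k^2)^{\a-1}\lesssim\mu^{\a-1/2}$. If $\g\ge\f14$, then $\a=\f12$ and it is
\[\lesssim\int_k\f{\mu^{1/2}}{\mu+k^2}+\la^4\int_k\ind_{|k|\le\e^{-1}}\br k^{4\g-2}\lesssim1+\sigma_\e^2\lesssim1.\qedhere\]
\end{proof}

\begin{prop}\label{prop:chaos}
Let $n\ge1$, $q\in\Lambda$ and $\mu\ge1\vee t^{-1}$. Put $\Upsilon(p)=(1+p^2/\mu)^{-1/2-\t}$. Then
\[\E\Big|\int Z_n^{e_q}(t)d\nu\Big|^2\le e^{\mu t}(C\mu^{-\t})^n\mu^{-1/2}\int_p\Upsilon(p)\Big|\int e_pd\nu\Big|^2.\]
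If $t\ge3\e^2$, the right-hand side may be multiplied by $\Upsilon(q)$.
\end{prop}

\begin{proof}
We estimate \eqref{eq:white}. Put $s_0=0$, $s_{n+1}=t$, $u_j=s_{j+1}-s_j$ and $p_j=q+k_{j+1}+\dots+k_n$. Then $G=G_0\int e_{p_0}d\nu$, where
\[G_0=\bE_t\exp\Big(i\sum_{j=0}^np_j(B_{s_{j+1}}-B_{s_j})\Big).\]
We apply Lemma \ref{lem:tilt}(3) to the following intervals: the first third of $[0,s_1]$; the middle third of $[s_j,s_{j+1}]$ for each $0<j<n$ with $u_j\ge3\e^2$; and, if $t\ge3\e^2$, the last third of $[s_n,t]$. They are at mutual distance at least $\e^2$. For every omitted index we have $\bar p_j^2u_j\le3$. Therefore
\begin{align}\label{eq:G0}
|G_0|\le C^n\prod_{j=0}^n(1+\tilde p_j^2u_j)^{-1},
\end{align}
where $\tilde p_0=p_0$, $\tilde p_n=q$ if $t\ge3\e^2$, and $\tilde p_j=\bar p_j$ in all other cases.

Some $u_j$ is at least $t/(n+1)$, and for this index
\[(1+\tilde p_j^2u_j)^{-2}\le\f{n+1}{1+\tilde p_j^2t}\le\f{(n+1)\mu}{\mu+\tilde p_j^2}.\]
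We integrate over the other $u_i$, using $1\le e^{\mu t}\prod_{i\ne j}e^{-\mu u_i}$ and
\[\int_0^\infty e^{-\mu u}(1+p^2u)^{-2}du\le\f2{\mu+p^2}.\]
Summing over the choice of $j$, we get
\[\int_{0<s_1<\dots<s_n<t}|G_0|^2ds\le C^ne^{\mu t}\f\mu{(\mu+p_0^2)(\mu+\tilde p_n^2)}\prod_{j=1}^{n-1}w(p_j).\]
Next we use the second bound of Lemma \ref{lem:schur} for $a(p_{n-1}-q)$, and the third bound $n-1$ times:
\[\int_{p_1,\dots,p_{n-1}}\prod_{j=1}^na(p_{j-1}-p_j)\prod_{j=1}^{n-1}w(p_j)\le C^n\mu^{-\t(n-1)-\a/2}\psi(p_0)\psi(q).\]
Finally, $\psi(p_0)/(\mu+p_0^2)\lesssim\mu^{\a/2-1}\Upsilon(p_0)$ and $\psi(q)/(\mu+\tilde p_n^2)\lesssim\mu^{\a/2-1}\Upsilon(\tilde p_n)$. Since $\t+\f\a2=\f12$, the total power of $\mu$ is $-\t n-\f12$.
\end{proof}

\subsection{Moments and tightness}

\begin{prop}\label{prop:moments}
Fix $m\ge2$ and $T>0$. For $t\in(0,T]$, $|x-x'|\le1$, $q\in\Lambda$ and $g\in C(\T_L)$,
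\begin{gather}
\|Z^1(t,x)-1\|_m\lesssim t^{\t/2},\label{eq:one}\\
\|Z^g(t,x)\|_m\lesssim\big(\bE_t|g(x+B_t)|^{2m}\big)^{1/(2m)},\label{eq:local}\\
\|Z^{e_q}(t,x)-Z^{e_q}(t,x')\|_m\lesssim\br q^\t|x-x'|^\t.\label{eq:space}
\end{gather}
If $t\ge t_0\ge3\e^2$, the factor $\br q^\t$ may be replaced by $C(t_0)\br q^{-1/2-\t}$.
\end{prop}

\begin{proof}
We use Proposition \ref{prop:chaos} with $\mu=A/t$, where the constant $A\ge1\vee T$ is so large that $Cm\mu^{-\t}\le\f14$. By (T1), the chaos expansions then converge geometrically in $L^m$.

For $\nu=\delta_x$ we have $\mu^{-1/2}\int_p\Upsilon\lesssim1$, so $\sum_{n\ge1}\|Z_n^1(t,x)\|_m\lesssim t^{\t/2}$. Also $|N(t)-1|\lesssim t^\t$ by \eqref{eq:N}. This proves \eqref{eq:one}.

H\"older's inequality gives $|Z^g|^m\le(Z^{|g|^{2m}})^{1/2}(Z^1)^{m-1/2}$. Since $\E Z^{|g|^{2m}}(t,x)=N(t)\bE_t|g(x+B_t)|^{2m}$, the Cauchy--Schwarz inequality and \eqref{eq:one} give \eqref{eq:local}.

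For $\nu=\delta_x-\delta_{x'}$ and $r=|x-x'|$, we have
\[\mu^{-1/2}\int_p\Upsilon(p)(1\wedge p^2r^2)\lesssim\mu^\t r^{1+2\t}\int_p\br{rp}^{-1-2\t}\lesssim\mu^\t r^{2\t}.\]
So the terms $n\ge1$ contribute at most $Cr^\t$ to \eqref{eq:space}, and at most $C\Upsilon(q)^{1/2}r^\t$ if $t\ge3\e^2$. By Lemma \ref{lem:tilt}(3), the term $n=0$ contributes at most $C|q|^\t(1+q^2t)^{-1}r^\t$. Both forms of \eqref{eq:space} follow.
\end{proof}

\begin{prop}\label{prop:tight}
Suppose that $f=1$, or that $L=1$ and $f\in C(\T)$. Then the fields $Z_\e^f$ are tight in $C([0,\infty)\times\R)$. As maps from $[0,T]\times\R$ to $L^m$, they are uniformly bounded and uniformly equicontinuous. If $L=1$ and $f>0$, then $\log Z_\e^f$ is tight in $\cX^\eta$ for every $\eta\in(0,\t)$.
\end{prop}

\begin{proof}
Write $Z=Z_\e^f$. It is bounded in $L^m$ by \eqref{eq:comp} and \eqref{eq:one}. We first check that, for all $m$,
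\begin{align}\label{eq:space2}
\|Z(t,x)-Z(t,x')\|_m\lesssim|x-x'|^\t,\qquad t\in[t_0,T].
\end{align}
If $f=1$, or if $L=1$ and $f$ is a trigonometric polynomial, this holds with $t_0=0$ by \eqref{eq:space}. If $L=1$ and $t_0>0$, the constant is at most $C\sum_q|\hat f(q)|\br q^{-1/2-\t}\lesssim\|f\|$. By \eqref{eq:comp}, the bound for $t_0>0$ extends to all $f\in C(\T)$.

Assume \eqref{eq:space2}, and fix $(t,x)$ and $\eta<\t$. Let $d(y)$ be the distance from $y$ to $x$ in $\T_L$, and put $g=d^\eta+d$. Kolmogorov's criterion on unit intervals, together with $\sum_jj^{-m}<\infty$, shows that $\mathfrak K=\sup_{y\ne x}|Z(t,y)-Z(t,x)|/g(y)$ has bounded moments of all orders. By positivity,
\[|Z(t+\delta,x)-Z(t,x)|\le\mathfrak K\,U_{t,t+\delta}g(x)+|Z(t,x)|\,|U_{t,t+\delta}1(x)-1|.\]
For $\delta\le1$ the right-hand side has $L^m$ norm $O(\delta^{\eta/2})$, by \eqref{eq:one}, \eqref{eq:local} and Lemma \ref{lem:tilt}(1). Hence, for every $\eta<\t$, the parabolic $\eta$-H\"older norms of $Z$ on compact subsets of $[t_0,T]\times\R$ have bounded moments. This gives tightness and equicontinuity when $t_0=0$ is allowed. They extend to all $f\in C(\T)$ by \eqref{eq:comp} and uniform approximation.

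It remains to bound $Z$ from below when $L=1$, which we do by an iteration in the spirit of \cite{Mue}. By the H\"older bound for $Z^1$, the event that $U_{s,t}1(x)<\f12$ for some $t\in[s,s+\delta]$ and $x\in\T$ has probability $O(\delta^2)$. Divide $[0,T]$ into $n$ equal intervals. By positivity and the composition rule, $Z\ge2^{-n}\min f$ on $[0,T]\times\T$ outside an event of probability $O(1/n)$. This proves the last claim.
\end{proof}

\section{Convergence for $0\le\g<\f14$}\label{sec:sub}

Let $L=1$ and $\la\to\la_0$. With $\nu=\delta_x$ in \eqref{eq:G}, $Z_n^f(t,x)$ is the multiple Wiener integral of the kernel
\begin{align}\label{eq:kernel}
(r_j,y_j)_{j\le n}\mapsto\f{(-\la)^n}{n!}\int_k\int_\om\hat G(\om,k)\prod_{j=1}^n|k_j|^\g\hat\rho(\e^2\om_j,\e k_j)e^{i\om_j(t-r_j)-ik_jy_j}.
\end{align}
If $(\la,\hat\rho,\bE_t)$ is replaced by $(\la_0,1,\bE)$, we get the kernel of the $n$-th iterated It\^o integral in the mild formulation of $\d_tZ=\d_x^2Z+\la_0Z\d_x^\g\xi$, $Z(0)=f$. The It\^o solution is the sum of these integrals. The convergence of that series is part of the next statement.

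\begin{prop}\label{prop:sub}
For $f\in C(\T)$ and every $(t,x)$, $Z_\e^f(t,x)$ converges in $L^2$ to the It\^o solution.
\end{prop}

\begin{proof}
Fix $n$. By Lemma \ref{lem:tilt}(2), the finite-dimensional laws of $B$ under $\bE_t$ converge to those under $\bE$. So for each fixed $k$, $G(\cdot,k)$ converges pointwise and boundedly, hence in $L^2(ds)$. It follows that the part of \eqref{eq:kernel} with $\max_j|k_j|\le A$ converges in $L^2$ to the same part of the It\^o kernel.

Let $f=e_q$. Choose $\g'\in(\g,\f14)$, and define $a'$ as in \eqref{eq:S} with $\g'$ in place of $\g$. If $\max_j|k_j|>A$ and $\e\le1/A$, then
\[\prod_ja(k_j)\le A^{-2(\g'-\g)}\prod_ja'(k_j).\]
The proof of Proposition \ref{prop:chaos} uses only \eqref{eq:G0} and Lemma \ref{lem:schur}, so it also bounds \eqref{eq:white} with $a'$ in place of $a$. Thus the remaining part of the kernel tends to zero as $A\to\infty$, uniformly in $\e\le1/A$. Hence each chaos converges. The sum over $n$ converges uniformly by Proposition \ref{prop:chaos} with large $\mu$, and $N(t)\to1$.

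For general $f$, \eqref{eq:comp} shows that $Z_\e^f(t,x)$ is Cauchy in $L^2$. The first paragraph identifies the chaos components of its limit.
\end{proof}

Tightness in $\cX^\eta$ and convergence in probability at every point imply convergence in probability in $\cX^\eta$. So Propositions \ref{prop:tight} and \ref{prop:sub} prove Theorem \ref{thm:main}(1).

\section{Convergence for $\g\ge\f14$}\label{sec:super}

Assume that $\sigma_\e\to\sigma<\infty$. Then $\t=\f14$ and $\la\to0$. We treat two cases together: $L=1$ with $\X=\T$, and $L=L_\e\to\infty$ with $\X=\R$. In the second case, compactly supported functions on $\R$ are regarded as functions on $\T_L$. Let $P_t=e^{t\d_x^2}$ on $\X$.

\subsection{Variance over a short time}
Fix a real $\vp\in C_c^\infty(\X)$. For $\delta\in(0,1]$ put
\[Y_n=Z_n^\vp(\delta,\cdot),\qquad Q_\delta(g)=\int_0^\delta\|P_sg\cdot P_{\delta-s}\vp\|^2ds.\]

\begin{prop}\label{prop:short}
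Let $g\in L^2(\X)$ be real and supported in a fixed compact set. Uniformly in $\delta$ and $g$,
\begin{align}\label{eq:high}
\sum_{n\le2}\E(Y_n,g)^2\lesssim\|g\|^2,\qquad\sum_{n\ge3}\E(Y_n,g)^2\lesssim\delta^{5/4}\|g\|^2.
\end{align}
For fixed $\delta$, as $\e\to0$,
\[(Y_0,g)\to(P_\delta\vp,g),\qquad\E(Y_1,g)^2\to0,\qquad\E(Y_2,g)^2\to\sigma^2Q_\delta(g),\]
uniformly for $g$ in compact subsets of $L^2$.
\end{prop}

\begin{proof}
We have $\|Y_0\|\le\|\vp\|$. For $n\ge1$, write $Y_n=\int_q\hat\vp(q)Z_n^{e_q}(\delta)$ and apply Proposition \ref{prop:chaos} with $\nu=g\,dx$ and $\mu=A/\delta$, for a large constant $A$. Since $\int_q|\hat\vp|\lesssim1$, this gives
\[\E(Y_n,g)^2\lesssim(C\mu^{-1/4})^n\mu^{-1/2}\|g\|^2,\]
and \eqref{eq:high} follows. By \eqref{eq:high}, it suffices to prove the limits for a fixed smooth $g$.

With $K=k_1+\dots+k_n$, the kernel \eqref{eq:G} is
\begin{align}\label{eq:G2}
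G(s,k)=\int_q\hat\vp(q)\hat g(-q-K)\bE_te^{i(qB_t+\sum_jk_jB_{s_j})},\qquad t=\delta,\ s\in[0,\delta]^n.
\end{align}
Thus $|G|\lesssim\br K^{-M}$ for every $M$. The limit for $n=0$ follows from Lemma \ref{lem:tilt}(2). For $n=1$, \eqref{eq:white} gives $\E(Y_1,g)^2\lesssim\la^2\to0$.

Let $n=2$ and $(k_1,k_2)=(k,K-k)$. The terms with $|k|<1$ contribute $O(\la^4)$ to \eqref{eq:iso}. For $|k|\ge1$ define
\[G_k(s,u,K)=G\big((s,s+u/k^2),(k,K-k)\big).\]
We apply Lemma \ref{lem:tilt}(3) to the single interval between $s_1$ and $s_2$. Its length is $\tau=|u|/k^2\le1$, and the frequency on it is $p=q+k$ or $p=q+K-k$. Since $1+|u|=1+k^2\tau\lesssim\br q^2\br K^2(1+p^2\tau)$, we obtain
\begin{align}\label{eq:dom}
|G_k(s,u,K)|\lesssim\ind_{[0,\delta]}(s)\br K^{-M}(1+|u|)^{-1}
\end{align}
for every $M$. Put
\[F(s,K)=\ind_{[0,\delta]}(s)\int_q\hat\vp(q)\hat g(-q-K)e^{-(q+K)^2s-q^2(\delta-s)}.\]
By Plancherel's theorem, $\int_K\int|F|^2ds\to Q_\delta(g)$. By Lemma \ref{lem:tilt}(2), replacing $\bE_t$ by $\bE$ in \eqref{eq:G2} causes an error $O(\b^2)$. Computing the Gaussian expectation, we see that
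\begin{align}\label{eq:Glim}
G_k(s,u,K)-e^{-|u|}F(s,K)\to0\qquad(\e\to0,\ |k|\to\infty)
\end{align}
for almost every $(s,u)$, locally uniformly in $K$. By \eqref{eq:dom}, this also holds in $L^2$ in the variables $(s,u,K)$, with any polynomial weight in $K$.

In \eqref{eq:iso} we substitute $\om_1=\om-k^2v$ and $\om_2=k^2v$. Then $\hat G=k^{-2}\hat G_k(\om,v,K)$, where $\hat G_k$ is the Fourier transform in $(s,u)$. This gives
\begin{align}\label{eq:J}
\E(Y_2,g)^2=\la^4\int_k\ind_{|k|\ge1}|k|^{4\g-2}J_\e(k)+O(\la^4),
\end{align}
where $v$ is treated as a temporal frequency and
\begin{multline*}
J_\e(k)=\f12\int_K\int_\om\int_v\Big|1-\f Kk\Big|^{2\g}|\hat\rho(\e^2(\om-k^2v),\e k)|^2\\
\times|\hat\rho(\e^2k^2v,\e(K-k))|^2|\hat G_k(\om,v,K)|^2.
\end{multline*}
By \eqref{eq:dom}, $J_\e(k)\lesssim\br{\e k}^{-M}$ for every $M$. Suppose that $\e\to0$, $|k|\to\infty$ and $\e k\to y\in\R$. By \eqref{eq:Glim} we may replace $\hat G_k$ by $2\hat F(\om,K)/(1+v^2)$. Since $|\hat F|\lesssim\br\om^{-1}\br K^{-M}$, dominated convergence yields
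\[J_\e(k)\to j(y)Q_\delta(g),\qquad j(y)=\f1\pi\int_\R\f{|\hat\rho(y^2v,y)|^4}{(1+v^2)^2}dv.\]

If $\g>\f14$, then $|y|^{4\g-2}$ is locally integrable. The sum in \eqref{eq:J}, divided by $\e^{1-4\g}$, is a Riemann sum in $y=\e k$. It converges to
\[\f{Q_\delta(g)}{2\pi}\int_\R|y|^{4\g-2}j(y)dy=\kappa Q_\delta(g).\]

If $\g=\f14$, consider the range $A\le|k|\le(A\e)^{-1}$. When $A$ is large, $J_\e(k)$ is uniformly close there to $j(0)Q_\delta(g)=\f12Q_\delta(g)$. The sum $\int_k|k|^{-1}$ over this range is $\f1\pi\log\f1\e+O_A(1)$, and the other values of $k$ contribute $O_A(\la^4)$ to \eqref{eq:J}. In both cases \eqref{eq:J} converges to $\sigma^2Q_\delta(g)$.
\end{proof}

\subsection{Identification of the limit}

\begin{prop}\label{prop:super}
Let $f\in C(\T)$ be positive if $\X=\T$, and let $f=1$ if $\X=\R$. Then $Z_\e^f$ converges in law in $C([0,\infty)\times\X)$ to the solution of \eqref{eq:SHE} with $Z(0)=f$. If $\X=\T$, the convergence is joint with $\xi$, and $\tilde\xi$ is independent of $\xi$.
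\end{prop}

\begin{proof}
Write $Z_\e=Z_\e^f$, and let $(Z,\xi)$ be a limit in law of $(Z_\e,\xi)$ along a subsequence. We use the filtration generated by $(Z,\xi)$. If $\X=\R$, all references to $\xi$ and to $W$ below are omitted. By Proposition \ref{prop:tight}, $Z$ is bounded and uniformly continuous from $[0,T]\times\X$ to every $L^m$. We verify the hypothesis of (T3).

Fix real $\vp,\vp_1\in C_c^\infty(\X)$, and put $M_t=M_t(\vp)$ and $W_t=\xi(\ind_{[0,t]}\otimes\vp_1)$. Fix $0\le t'<t\le T$ and $\delta\in(0,1]$, and denote increments over $[t,t+\delta]$ by $\Delta$. Let $\Psi$ be a continuous function, bounded by $1$, of finitely many evaluations of $(Z,\xi)$ up to time $t'$. Let $\Psi_\e$ be the same function of $(Z_\e,\xi)$.

\emph{Step 1: separation from the past.} Let $Y=U_{t,t+\delta}^*\vp$. It is $Z^\vp(\delta)$ for the time-reversed field, so Proposition \ref{prop:short} applies to its chaos components. Let $d(y)$ be the distance from $y$ to the support of $\vp$. By \eqref{eq:local} and Lemma \ref{lem:tilt}(1),
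\[\|Y(y)\|_4\lesssim1\wedge\delta^2d(y)^{-4}.\]
Choose $\chi\in C_c^\infty(\X)$ equal to $1$ on $\{d\le1\}$, and put $g_\e=\chi Z_\e(t-\e^2)$. The last bound and the equicontinuity in Proposition \ref{prop:tight} give
\begin{align}\label{eq:split}
(Z_\e(t+\delta),\vp)=(Z_\e(t),Y)=(g_\e,Y)+r_\e,\qquad\limsup_{\e\to0}\|r_\e\|_2\lesssim\delta^2.
\end{align}
For small $\e$, the pair $(\Psi_\e,g_\e)$ depends on the noise before time $t-\f{\e^2}2$, and $(Y,\Delta W)$ on the noise after that time. So these pairs are independent.

\emph{Step 2: conditional moments.} For deterministic $g$, put $D(g)=(g,Y)-(g,P_\delta\vp)$. We use Proposition \ref{prop:short}, the limit $N(\delta)\to1$, and the fact that $\Delta W$ lies in the first chaos. They give
\begin{gather*}
\E D(g)=o(1),\qquad\E[D(g)\Delta W]=o(1),\\
\E D(g)^2=\sigma^2Q_\delta(g)+O(\delta^{5/4}\|g\|^2)+o(1)
\end{gather*}
as $\e\to0$. The terms $o(1)$ are bounded by $C(1+\|g\|^2)$ and vanish uniformly on compact subsets of $L^2$. The $g_\e$ are tight in $L^2$ and have bounded moments of all orders. So we may condition on $(\Psi_\e,g_\e)$, use \eqref{eq:split}, and let $\e\to0$. For $D=(Z(t+\delta),\vp)-(\chi Z(t),P_\delta\vp)$, we obtain
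\[|\E[\Psi D]|+|\E[\Psi D\Delta W]|+\big|\E\big[\Psi\big(D^2-\sigma^2Q_\delta(\chi Z(t))\big)\big]\big|\lesssim\delta^{5/4}.\]

\emph{Step 3: the martingale problem.} We have $P_\delta\vp=\vp+\delta\vp''+O(\delta^2)$ uniformly. By the continuity of $Z$, it follows that $\Delta M=D+o(\delta)$ in $L^2$ as $\delta\to0$. Similarly, $Q_\delta(\chi Z(t))=\int_t^{t+\delta}\|Z(s)\vp\|^2ds+o(\delta)$ in $L^1$. Hence
\[\E[\Psi\Delta M],\qquad\E[\Psi\Delta M\Delta W],\qquad\E\Big[\Psi\Big((\Delta M)^2-\sigma^2\int_t^{t+\delta}\|Z(s)\vp\|^2ds\Big)\Big]\]
are all $o(\delta)$, uniformly in $t\in(t',T]$. Summing the first of these over finer and finer partitions shows that the continuous process $M$ is a martingale. So is $W$, by the independence in Step 1. Summing the other two then shows that $M$ is orthogonal to $W$ and has the quadratic variation required in (T3).

Thus $Z$ solves \eqref{eq:SHE}. If $\sigma=0$, it is deterministic. If $\sigma>0$ and $\X=\T$, then $Z>0$ by Proposition \ref{prop:tight}, so $\tilde\xi$ is obtained by integrating $(\sigma Z)^{-1}$ against $M$. It is therefore orthogonal to $\xi$, and independent of $\xi$ by L\'evy's characterization. The law of the limit is now determined, so the whole family converges.
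\end{proof}

Propositions \ref{prop:tight} and \ref{prop:super} prove Theorem \ref{thm:main}(2).

\begin{proof}[Proof of Theorem \ref{thm:meso}(2)]
Put $\ell=\sigma_\e^{-2}$, which tends to zero. By scaling, $h_\e(\ell^2t,\ell x)$ solves \eqref{eq:main} on $\T_{1/\ell}$, for another white noise, with mollification scale $\e'=\e/\ell$, amplitude $\la'=\ell^{1/2-\g}$ and constant $\ell^2C_\e$. By Brownian scaling, this is the constant of Proposition \ref{prop:const} for the new parameters. Since $\g<\f12$, we have $\e'\to0$ and $\la'\le1$. The quantity \eqref{eq:sigma} for $(\e',\la')$ equals $\ell\kappa\e^{1-4\g}=1$ if $\g>\f14$, and $\f\ell{2\pi}\log\f\ell\e\to1$ if $\g=\f14$. We apply Proposition \ref{prop:super} with $\X=\R$, and take logarithms using (T4).
\end{proof}

\section{Divergence for $\g\ge\f14$}\label{sec:div}

In this section $L=1$, and neither $\sigma_\e$ nor $\b$ is assumed to be bounded. Let $\nu$ be a probability measure on $[t_0,T]\times\T$ with $t_0>0$, and put $H=\int h_\e d\nu$. Changing $C_\e$ only adds a constant to $H$, so we take $C_\e=0$.

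\subsection{Derivatives with respect to the noise}
Put $T'=T+2$. Expanding $\xi$ in a Fourier series on $[-1,T+1]\times\T$, we can write on $[0,T]\times\T$
\begin{align}\label{eq:series}
V(t,x)=\sum_{j=(\om,k)}\Big(\f{2S_j}{T'}\Big)^{1/2}\zeta_j\cdot\big(\cos(\om t+kx),\sin(\om t+kx)\big).
\end{align}
Here $\om\in\f{2\pi}{T'}\Z$, $k\in2\pi\Z$ is positive, $S_j=S(\om,k)$, and the $\zeta_j$ are independent standard Gaussian vectors in $\R^2$. Let $\nabla_j$ and $\Delta_j$ be the gradient and the Laplacian in $\zeta_j$.

For $z=(t,x)$, put $X=x+B$ and $\cH=h_0(X_t)+\int_0^tV(t-s,X_s)ds$, so that $h_\e(z)=\log\bE e^\cH$. Thus $H=H[V]$ is a convex functional of $V$, and it is $T$-Lipschitz for the uniform norm. Let $\bQ_z[F]=\bE[Fe^\cH]/\bE[e^\cH]$, and put
\[\Theta_j=\int_0^te^{i\phi_s}ds,\qquad\phi_s=\om(t-s)+kX_s.\]
Differentiation gives
\begin{align}\label{eq:deriv}
|\nabla_jh_\e(z)|^2=\f{2S_j}{T'}|\bQ_z\Theta_j|^2,\qquad\Delta_jh_\e(z)=\f{2S_j}{T'}\bQ_z|\Theta_j-\bQ_z\Theta_j|^2.
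\end{align}

\begin{lemm}\label{lem:deriv}
Let $c_j=\f2{T'}S_jk^2/(k^4+\om^2)$. There are random variables $\varrho_j\ge0$ such that
\[\Delta_jH\ge c_j(t_0-\varrho_j),\qquad|\nabla_jH|^2\le c_j\varrho_j,\]
and, uniformly in $k$,
\[\sum_{|\om|\le k^2}\E\varrho_{(\om,k)}\lesssim1+\b^2\e^{-2}.\]
\end{lemm}

\begin{proof}
Fix $z$ and the noise. The density of $\bQ_z$ is bounded above and below. By the martingale representation theorem and Girsanov's theorem, $dX_s=v_sds+\sqrt2dW_s$ under $\bQ_z$, where $W$ is a standard Brownian motion and $v$ is adapted. The relative entropy of $\bQ_z$ is
\[\f14\bQ_z\int_0^tv_s^2ds=\bQ_z\cH-\log\bE e^\cH\le\log\bE e^{2\cH}-2\log\bE e^\cH,\]
where we used $\bQ_z\cH\le\log\bQ_ze^\cH$. Jensen's inequality gives $\E\log\bE e^\cH\ge-\sup|h_0|$ and $\E\log\bE e^{2\cH}\le2\sup|h_0|+4\sup\Phi_t$. Hence, by \eqref{eq:Phi},
\begin{align}\label{eq:entropy}
\E\bQ_z\int_0^tv_s^2ds\lesssim1+\b^2\e^{-2}.
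\end{align}

It\^o's formula for $e^{i\phi_s}$ gives
\[\f{k^2+i\om}{ik}\Theta_j=\sqrt2\int_0^te^{i\phi_s}dW_s+r_j,\qquad r_j=\int_0^te^{i\phi_s}v_sds+\f{e^{i\phi_0}-e^{i\phi_t}}{ik}.\]
Under $\bQ_z$, the martingale term has mean zero and variance $2t$. So the left-hand side has variance at least $t-\bQ_z|r_j|^2$, and its mean has squared modulus at most $\bQ_z|r_j|^2$. Put $\varrho_j=\int\bQ_z|r_j|^2\nu(dz)$. The first two claims follow from \eqref{eq:deriv} and Jensen's inequality.

For fixed $k$, Bessel's inequality for the function $s\mapsto e^{ikX_s}v_s$ gives
\[\sum_{|\om|\le k^2}|r_{(\om,k)}|^2\lesssim1+\int_0^tv_s^2ds.\]
With \eqref{eq:entropy}, this proves the last claim.
\end{proof}

Suppose now that $\e\le\b\le\e^c$ for a fixed $c>0$. Choose $c_0>0$ such that $|\hat\rho|\ge\f12$ on $[-c_0^2,c_0^2]\times[-c_0,c_0]$, and let
\[\cA=\{j=(\om,k):\ \b^{1/2}\le\e k\le c_0,\ |\om|\le k^2\}.\]
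On $\cA$, $c_j$ is comparable to $\la^2k^{2\g-2}$. For each $k$ the number of values of $\om$ is comparable to $k^2$, and $1+\b^2\e^{-2}\le2\b k^2$. Therefore
\begin{gather}
\sum_{j\in\cA}c_j^i\,\E\varrho_j\lesssim\b\sum_{j\in\cA}c_j^i\qquad(i=1,2),\label{eq:error}\\
\sum_{j\in\cA}c_j\gtrsim\b^2\e^{-2},\qquad\sum_{j\in\cA}c_j^2\gtrsim\sigma_\e^2.\label{eq:sums}
\end{gather}
For $\g=\f14$, the last bound uses $\log\f1\b\ge c\log\f1\e$.

\subsection{Lower bounds on the fluctuations}
Given a bounded interval $I$, fix a smooth function $F$ such that
\[0\le F\le|I|+2,\qquad\ind_I\le F'\le1,\qquad|F''|\le2.\]
Gaussian integration by parts, applied once and twice, gives
\begin{align}
\E\big[(|\zeta_j|^2-2)F(H)\big]&=\E\big[F'(H)\,\zeta_j\cdot\nabla_jH\big]\label{eq:ibp1}\\
&=\E\big[F'(H)\Delta_jH+F''(H)|\nabla_jH|^2\big].\label{eq:ibp2}
\end{align}
The variables $|\zeta_j|^2-2$ are independent and centered, with variance $4$.

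\begin{prop}\label{prop:weak}
Fix $c>0$. If $\e\le\b\le\e^c$, then $\P(H\in I)\lesssim(1+|I|)\sigma_\e^{-1}+\b$.
\end{prop}

\begin{proof}
Put $s^2=\sum_{j\in\cA}c_j^2$. We multiply \eqref{eq:ibp2} by $c_j$ and sum over $\cA$. By the Cauchy--Schwarz inequality, the left-hand side is at most $2(|I|+2)s$. By Lemma \ref{lem:deriv} and \eqref{eq:error}, the right-hand side is at least
\[t_0s^2\P(H\in I)-3\sum_{j\in\cA}c_j^2\E\varrho_j\ge s^2\big(t_0\P(H\in I)-C\b\big).\]
Since $s\gtrsim\sigma_\e$ by \eqref{eq:sums}, the claim follows.
\end{proof}

For larger $\b$ we use convexity to compare with a weaker noise.

\begin{prop}\label{prop:strong}
If $\b\ge2\e^{1/16}$, then $\P(H\in I)\lesssim(1+|I|)\e^{1/4}$.
\end{prop}

\begin{proof}
Write $V=AV_0$, where $A=\b/(2\e^{1/16})\ge1$. The field $V_0/2$ has strength $\e^{1/16}$, so \eqref{eq:error} and \eqref{eq:sums} hold for it. By convexity and Gaussian integration by parts,
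\[\E H[V_0]-\E H[V_0/2]\ge\sum_j\E\big[\zeta_j\cdot\nabla_j(H[V_0/2])\big]=\sum_j\E\Delta_j(H[V_0/2]).\]
All terms on the right are nonnegative. By Lemma \ref{lem:deriv}, those in $\cA$ add up to at least $n_\e:=c_1\e^{-15/8}$ for some constant $c_1>0$. Since $\E H[V_0/2]\ge H[0]$ by Jensen's inequality, we obtain
\begin{align}\label{eq:mean}
\E H[V_0]-H[0]\ge n_\e.
\end{align}
By \eqref{eq:series}, $\sum_j\f{2S_j}{T'}|\Theta_j|^2=2\Phi_t$. Hence \eqref{eq:deriv}, \eqref{eq:Phi} and the Gaussian Poincar\'e inequality, all applied to $V_0$, give $\operatorname{Var}H[V_0]\lesssim\e^{-15/8}$.

Let $\cB=\{j:|\om|\le\e^{-13/6},\ k\le\e^{-13/12}\}$, so that $|\cB|\lesssim\e^{-13/4}$. Let $V_0^\sharp$ be the part of the series for $V_0$ with $j\notin\cB$. The amplitude of $V_0$ is $2\e^{\g-7/16}$ and $\hat\rho$ decays rapidly, so $\E\sup|V_0^\sharp|\lesssim1$. Thus
\[\mathcal E=|H[V_0]-\E H[V_0]|+T\sup|V_0^\sharp|\]
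satisfies $\E\mathcal E\lesssim\e^{-15/16}$. We use convexity first in $(\zeta_j)_{j\in\cB}$ and then along the ray through $V_0$. With \eqref{eq:mean}, this gives
\begin{align*}
\sum_{j\in\cB}\zeta_j\cdot\nabla_jH&\ge H[AV_0]-H[AV_0^\sharp]\\
&\ge A\big(H[V_0]-H[0]-T\sup|V_0^\sharp|\big)\ge A(n_\e-\mathcal E).
\end{align*}
Summing \eqref{eq:ibp1} over $\cB$, we get
\[A\big(n_\e\P(H\in I)-\E\mathcal E\big)\le2(|I|+2)|\cB|^{1/2}\lesssim(1+|I|)\e^{-13/8}.\]
Since $A\ge1$, the claim follows.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm:main} and \ref{thm:meso}]
Theorem \ref{thm:meso}(1) is Proposition \ref{prop:weak} with $\b=\e^{1/2-\g}$.

The bound \eqref{eq:anti} is trivial if $\sigma_\e\le1$. If $\sigma_\e>1$, then $\b^4\gtrsim\e/\log\f1\e$, so that $\b\ge\e$ for small $\e$. We then use Proposition \ref{prop:weak} with $c=\f1{20}$ if $\b<2\e^{1/16}$, and Proposition \ref{prop:strong} otherwise. This proves Theorem \ref{thm:main}(3).

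Finally, if $\sigma_\e$ stays bounded, then $h_\e$ is tight by Proposition \ref{prop:tight}, for the constants of Proposition \ref{prop:const}. Otherwise $\g\ge\f14$ and $\sigma_\e\to\infty$ along a sequence $\e\downarrow0$. Along that sequence, \eqref{eq:anti} shows that $|h_\e(1,0)|\to\infty$ in probability for every choice of $C_\e$, so $h_\e$ is not tight.
\end{proof}

\end{document}
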